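\documentclass[preprint,12pt]{elsarticle}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\begin{frontmatter}

\title{Harper's inequality for interactive protocols}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine exactly how far a strongly adaptive adversary who corrupts $t$ of the $n$ parties of a coin-flipping protocol can always raise the probability of a prescribed output. The number of turns and the length of the messages are arbitrary, and the extremal law is Poisson. We also show that majority is not an optimal protocol against such an adversary.
\end{abstract}

\begin{keyword}
Collective coin flipping; isoperimetric inequalities; adaptive adversaries; conjugate distributions; supermartingales
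\MSC Primary 60E15 \sep 60G42; secondary 68Q87 \sep 94A60
\end{keyword}

\end{frontmatter}

\section{Introduction}

Let $n$ parties broadcast random messages, one at a time, and let the output of this protocol, $0$ or $1$, be a function of the transcript. Denote by $p$ the probability of the output $1$ when all parties are honest. How much can an adversary who corrupts $t$ parties increase this probability, whatever the protocol? Questions of this kind go back to Ben-Or and Linial (1985, \cite{BL85}). The prototype of an exact answer is the inequality of Harper (1966, \cite{Ha66}). If each party sends one fair bit, and the adversary may change $t$ bits after seeing them all, then
\begin{equation}\label{harper}
p\geq \mathbb{P}(\mathrm{Bin}(n,\tfrac12)\geq k)\quad\Longrightarrow\quad
\mathbb{P}(\mbox{output }1)\geq \mathbb{P}(\mathrm{Bin}(n,\tfrac12)\geq k-t)
\end{equation}
under the best attack, with equality for threshold functions. Lichtenstein, Linial and Saks (1989, \cite{LLS89}) found the counterpart of (\ref{harper}) for an adversary who must corrupt a party before seeing its bit. Longer messages were treated by Goldwasser, Kalai and Park (2015, \cite{GKP15}), Kalai, Komargodski and Raz (2018, \cite{KKR18}), Etesami, Mahloujifar and Mahmoody (2020, \cite{EMM20}), Khorasgani, Maji and Wang (2020, \cite{KMW20}) and Etesami, Gao, Mahloujifar and Mahmoody (2021, \cite{EGMM21}).

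These bounds concern \emph{single-turn} protocols, where each party speaks once. The conditional probability of the output is then a martingale with $n$ steps, and one corruption buys one step. When the parties speak repeatedly, the number of steps is unbounded, and the influence of a party may depend on everything said before.

For general protocols the answer depends on the adversary. Goldreich, Goldwasser and Linial (1998, \cite{GGL98}) showed that some set of $t$ parties, fixed in advance, can achieve
\begin{equation}\label{ggl}
\mathbb{P}(\mbox{output }1)\geq p^{1-t/n}.
\end{equation}
An \emph{adaptive} adversary, who chooses the parties during the execution but before they speak, cannot always do better: consider the conjunction of $n$ bits with mean $p^{1/n}$. Haitner and Karidi-Heller (2020, \cite{HK20}) proved that $\sqrt n\,\mathrm{polylog}(n)$ adaptive corruptions force \emph{one} of the two outputs, up to an error $1/\log\log n$, but the adversary does not choose which.

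There remains the \emph{strongly adaptive} adversary of \cite{GKP15}, who sees a message before deciding whether to corrupt its sender and replace it. This is the online version of Harper's adversary. In \cite{HK20} it is asked in which models the output can be chosen, and a strongly adaptive attack with $\sqrt n\,\mathrm{polylog}(n)$ corruptions is announced. It is also asked there whether the error can be reduced to $2^{-\mathrm{polylog}(n)}$. The broader problem of finding the optimal protocols and the exact constants is stressed in \cite{KMW20}. For the strongly adaptive adversary and general protocols, we know of no analogue of (\ref{harper}), nor even of the correct constant in front of $t/\sqrt n$.

The purpose of this paper is to give this analogue. Let $Y_\lambda$ be a Poisson variable with mean $\lambda$. We prove (see Theorem \ref{th1}) that, for every $n$-party protocol,
\begin{equation}\label{main}
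p\geq \mathbb{P}(Y_\lambda\geq n)\quad\Longrightarrow\quad
\mathbb{P}(\mbox{output }1)\geq \mathbb{P}(Y_\lambda\geq n-t)
\end{equation}
under the best strongly adaptive attack with $t$ corruptions. The bound is best possible for all $n$, $t$ and $\lambda$. In particular (see Corollary \ref{co1}), the attack fails with probability at most
\begin{equation}\label{main2}
\exp\left\{-\frac{1}{2n}\Big(t-\sqrt{2n\log(1/p)}\Big)^2\right\},\qquad t\geq\sqrt{2n\log(1/p)}.
\end{equation}
In the Gaussian range, (\ref{main}) is a shift by $t/\sqrt n$ standard deviations, whereas (\ref{harper}) is a shift by $2t/\sqrt n$. So interaction doubles the number of corruptions needed to reach a prescribed output. It also helps when both outputs must be protected: there are protocols which tolerate $\sqrt2$ times as many corruptions as majority (see Theorem \ref{th3}).

One of our arguments draws on the proof of Hoeffding's inequality for supermartingales by Fan, Grama and Liu \cite{FGL12}. They pass to a conjugate distribution, compare each increment with the extremal two-point law, and pool the conditional variances into one budget, however unevenly these are spread. We use the first and last of these steps with parties in place of increments: the conjugate density is factorized over the parties and their costs are pooled by Jensen's inequality. This gives an explicit attack with the sharp exponential rate (Theorem \ref{th2}). To reach the exact value, we compare each party with a Bernoulli variable and let one Poisson variable serve as the common budget. The weights in this comparison correspond to a conjugate distribution with the exponential factor replaced by a binomial coefficient. The device of varying one Bernoulli parameter at a time is borrowed from Hoeffding \cite{Ho56}.

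Section \ref{sec2} contains the statements. The theorems are proved in Section \ref{sec3} and the corollaries in Section \ref{sec4}.

\section{Main Results}\label{sec2}

A \emph{protocol} $\Pi$ for the parties $[n]=\{1,...,n\}$ is a finite rooted tree. Each inner node $u$ carries a speaker $i(u)\in[n]$ and a probability $\pi(\cdot|u)$ with positive weights on its children, which are the possible messages. Each leaf carries an output, $0$ or $1$. The honest execution descends from the root according to $\pi$. We write $P(u)$ for the probability that it passes through $u$, and $p(\Pi)$ for the probability that its output is $1$.

A \emph{strongly adaptive adversary} acts as follows. If the speaker at $u$ is corrupted, the adversary chooses the child. Otherwise a child is drawn from $\pi(\cdot|u)$ and shown to the adversary, who either lets it stand, or corrupts the speaker and chooses the child. Corruptions are permanent.

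For $S\subseteq[n]$ with $|S|\leq t$, let $W_t(\Pi,S)$ be the largest probability of the output $1$ when the parties in $S$ are corrupted from the start and $t-|S|$ more corruptions are allowed. Set $W_t(\Pi)=W_t(\Pi,\emptyset)$. Suppose that the root has speaker $i$, and that its children $c$ have probabilities $\pi_c$ and subtrees $\Pi_c$. By backward induction,
\begin{equation}\label{rec}
W_t(\Pi,S)=\begin{cases}
\max_c W_t(\Pi_c,S), & i\in S,\\[2pt]
\sum_c\pi_c\,W_t(\Pi_c,S), & i\notin S,\ |S|=t,\\[2pt]
\sum_c\pi_c\max\{W_t(\Pi_c,S),\,W_t(\Pi,S\cup\{i\})\}, & i\notin S,\ |S|<t.
\end{cases}
\end{equation}

\begin{thm}\label{th1}
Let $n\geq1$, $0\leq t\leq n$ and $0<p<1$. Define $\lambda>0$ by $\mathbb{P}(Y_\lambda\geq n)=p$, and set
\[
I_n(t,p)=\mathbb{P}(Y_\lambda\geq n-t).
\]
Then every $n$-party protocol with $p(\Pi)\geq p$ satisfies
\begin{equation}\label{iso}
W_t(\Pi)\geq I_n(t,p).
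\end{equation}
Moreover, $I_n(t,p)$ is the infimum of $W_t(\Pi)$ over the $n$-party protocols with $p(\Pi)=p$, even if every message is a single bit.
\end{thm}

The theorem applies equally to the output $0$, and to any event determined by the transcript. For example, one corruption always gains at least $e^{-\lambda}\lambda^{n-1}/(n-1)!$, and $n-1$ corruptions achieve at least $1-e^{-\lambda}$. Neither value can be improved.

\begin{remark}\label{rem1}
The tree model covers parties with private coins. Given the transcript, the coins of different parties are independent, so the law of the next honest message depends only on the transcript. This remains true under our attacks, which only send messages of positive probability. Messages sent simultaneously can be listed in any order, and the adversary of \cite{GKP15}, who sees all of them, can imitate ours. Finally, nothing is gained by corrupting a party before it speaks.
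\end{remark}

The following consequence has the form of a concentration inequality.

\begin{corollary}\label{co1}
Let $\Pi$ be an $n$-party protocol with $p(\Pi)\geq p$, where $0<p<1$. Then, for $\sqrt{2n\log(1/p)}\leq t\leq n$,
\begin{equation}\label{conc}
1-W_t(\Pi)\leq \exp\left\{-\frac{1}{2n}\Big(t-\sqrt{2n\log(1/p)}\Big)^2\right\}.
\end{equation}
\end{corollary}

Thus $\sqrt{2n\log(1/p)}+\sqrt{2n\log(1/\varepsilon)}$ corruptions, rounded up, force the chosen output with probability $1-\varepsilon$. For single-turn protocols, bounds of this order are due to \cite{EMM20}. Inequality (\ref{conc}) extends them to all protocols. In the strongly adaptive model it gives the error $2^{-\mathrm{polylog}(n)}$ sought in \cite{HK20}, and for constant $p$ and $\varepsilon$ it needs no logarithmic factor.

We next describe $I_n$ in three ranges. Let $\Phi$ be the standard normal distribution function.

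\begin{corollary}\label{co2}
For fixed $p\in(0,1)$ and $n\to\infty$,
\begin{eqnarray}
I_n(t,p)&\to&\Phi\big(\Phi^{-1}(p)+x\big)\qquad\ \ \mbox{if } t/\sqrt n\to x\in[0,\infty),\label{gauss}\\
-\tfrac1n\log\big(1-I_n(t,p)\big)&\to&\tau+(1-\tau)\log(1-\tau)\quad\mbox{if } t/n\to\tau\in(0,1).\qquad\label{ld}
\end{eqnarray}
For fixed $n$ and $t$, and $p\to0$,
\begin{equation}\label{small}
I_n(t,p)\sim\frac{(n!)^{1-t/n}}{(n-t)!}\,p^{1-t/n}.
\end{equation}
\end{corollary}

For a threshold function of $n$ fair bits, the limit corresponding to (\ref{gauss}) is $\Phi(\Phi^{-1}(p)+2x)$. Hence Harper's bound does not survive interaction, and exactly a factor $2$ is lost. Formula (\ref{small}) shows what strong adaptivity adds to (\ref{ggl}) for rare events. The factor in front of $p^{1-t/n}$ tends to $e^t$ as $n\to\infty$.

The adversary of Theorem \ref{th1} is defined by the recursion (\ref{rec}), and we do not claim that it is efficient. The next result gives an explicit attack, which can also reproduce any prescribed law of the transcript.

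\begin{thm}\label{th2}
Let $Q$ be a probability on the leaves of an $n$-party protocol, and let $D=\sum_u Q(u)\log(Q(u)/P(u))$, the sum being over the leaves. There is a strongly adaptive adversary under which the transcript has law $Q$, and whose expected number of corruptions $\tau n$ satisfies
\begin{equation}\label{transport}
-\tau-\log(1-\tau)\leq D/n.
\end{equation}
In particular, $\tau n\leq\sqrt{2nD}$.
\end{thm}

If $Q$ is the honest law conditioned on the output $1$, then $D=\log(1/p(\Pi))$, the output is surely $1$, and the attack uses only the honest conditional probabilities of that output. The protocols which show the optimality of Theorem \ref{th1} also show that the left side of (\ref{transport}) cannot be increased. Theorem \ref{th2} is a version for protocols of Marton's transport inequality \cite{Ma86}. Attacks which tilt the honest law gently were used in \cite{HK20}, and our proof rests on a supermartingale of Az\'ema--Yor type \cite{AY79}.

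Our last result concerns the protection of both outputs. Let $W_t^*(\Pi)$ be the larger of $W_t(\Pi)$ and the corresponding value for the output $0$.

\begin{thm}\label{th3}
Assume that $t/\sqrt n\to x\in(0,\infty)$. There are $n$-party protocols $\Pi_n$ with $p(\Pi_n)=1/2$, whose messages are fair bits, such that
\begin{equation}\label{two}
\limsup_{n\to\infty}W_t^*(\Pi_n)\leq\Phi(\sqrt2\,x).
\end{equation}
\end{thm}

Majority has the limit $\Phi(2x)$. Ben-Or and Linial conjectured that majority is optimal against adaptive adversaries (see \cite{GKP15}). Theorem \ref{th3} shows that against strongly adaptive adversaries it is not optimal in the leading constant. By (\ref{gauss}), no protocol does better than $\Phi(x)$. We have not determined the best constant, between $1$ and $\sqrt2$, for this two-sided problem. The protocols in (\ref{two}) use walks stopped by their range; related stopping problems are studied in \cite{DGM09}.

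\section{Proof of Theorems}\label{sec3}

Fix integers $0\leq t<n$. To each point
\[
z=(a_1,...,a_n,\beta)\in\mathcal Z=[0,1]^n\times[0,\infty)
\]
we attach independent Bernoulli variables $B_j$ with means $a_j$, and an independent Poisson variable $Y$ with mean $\beta$. For $S\subseteq[n]$ set
\[
N_S=Y+\sum_{j\notin S}B_j,\qquad N=N_\emptyset,\qquad N_j=N_{\{j\}}.
\]
For $|S|\leq t$, define
\[
h(z)=\mathbb{P}(N\geq n),\qquad g_S(z)=\mathbb{P}(N_S\geq n-t),\qquad
w_S(z)=\frac{\beta^{\,t-|S|}}{(t-|S|)!}\prod_{j\in S}a_j ,
\]
with $0^0=1$. Unless otherwise stated, sums over $S$ run over the sets with $|S|\leq t$. All these functions are smooth in $z$. We write $\partial_j$ and $\partial_\beta$ for the derivatives in $a_j$ and $\beta$.

The weights $w_S$ come from the \emph{conjugate distribution} of $N$ whose density is proportional to $\binom Nt$. By (\ref{palm}) below, the law of $N-t$ under this distribution is the mixture of the laws of the $N_S$ with weights proportional to $w_S$.

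\begin{lemma}\label{lem1}
For all $z\in\mathcal Z$,
\begin{eqnarray}
\sum_S w_S\,g_S&=&\mathbb{E}\left[\binom Nt\mathbf 1_{\{N\geq n\}}\right],\label{id1}\\
\sum_S w_S\,\nabla g_S&=&\binom{n-1}{t}\nabla h.\label{id2}
\end{eqnarray}
Moreover, $\partial_\beta h=\mathbb{P}(N=n-1)$ and $\partial_jh=\mathbb{P}(N_j=n-1)$. If $h(z)>0$, then $\partial_jh(z)>0$ for every $j$.
\end{lemma}

\textbf{Proof.} The generating function of $N$ is
\[
G(y)=e^{\beta(y-1)}\prod_{j=1}^n\big(1+a_j(y-1)\big).
\]
Leibniz's rule gives $G^{(t)}(y)/t!=\sum_Sw_S\,\mathbb{E}y^{N_S}$. Comparing the coefficients of $y^k$, we get
\begin{equation}\label{palm}
\sum_Sw_S\,\mathbb{P}(N_S=k)=\binom{k+t}{t}\mathbb{P}(N=k+t),\qquad k\geq0.
\end{equation}
Summation over $k\geq n-t$ gives (\ref{id1}).

For any integer $r$ we have $\partial_\beta\mathbb{P}(N_S\geq r)=\mathbb{P}(N_S=r-1)$. Similarly, $\partial_j\mathbb{P}(N_S\geq r)$ equals $\mathbb{P}(N_{S\cup\{j\}}=r-1)$ if $j\notin S$, and $0$ if $j\in S$. This gives the derivatives of $h$. The $\beta$-component of (\ref{id2}) is (\ref{palm}) with $k=n-t-1$. The $j$-th component is the same identity at the point obtained from $z$ by setting $a_j=0$.

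Finally, the support of $N_j$ is an interval of integers whose least element is at most $n-1$. If $h>0$, then $\mathbb{P}(N_j\geq n-1)>0$, so this interval contains $n-1$. \hfill\qed

\vspace{0.3cm}
The next lemma removes a party which is corrupted from the start.

\begin{lemma}\label{lem2}
Let $t\geq1$ and $j\in[n]$. For every $n$-party protocol $\Pi$ there is a protocol $\Pi'$ for the parties $[n]\setminus\{j\}$ such that $p(\Pi')\geq p(\Pi)$ and
\[
W_t(\Pi,S\cup\{j\})\geq W_{t-1}(\Pi',S)\qquad\mbox{for } j\notin S,\ |S|\leq t-1.
\]
\end{lemma}

\textbf{Proof.} Working upwards from the leaves, replace each node of party $j$ by the subtree of a child with the largest probability of the output $1$. No replacement decreases this probability, so the resulting protocol $\Pi'$ has $p(\Pi')\geq p(\Pi)$. An adversary for $\Pi$ who controls $j$ can make these choices for $j$ and run any attack on $\Pi'$ against the other parties. \hfill\qed

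\vspace{0.3cm}
We now come to the main step. Inequality (\ref{iso}) is the case $a_1=...=a_n=0$ of the following lemma. The additional parameters are what makes an induction possible.

\begin{lemma}\label{lem3}
Let $0\leq t<n$, let $\Pi$ be an $n$-party protocol, and let $z\in\mathcal Z$ satisfy $h(z)\leq p(\Pi)$. Then
\begin{equation}\label{key}
\sum_S w_S(z)\big(W_t(\Pi,S)-g_S(z)\big)\geq0.
\end{equation}
\end{lemma}

\textbf{Proof.} We use induction on $t$, for all $n>t$ at once. For $t=0$, inequality (\ref{key}) is the assumption $p(\Pi)\geq h(z)$. Let $t\geq1$, assume the lemma for $t-1$, and use a second induction on the number of nodes of $\Pi$.

Suppose that $\Pi$ is a single leaf. If its output is $1$, then $W_t(\Pi,S)=1\geq g_S$. If its output is $0$, then $h(z)=0$, and $\sum_Sw_Sg_S=0$ by (\ref{id1}). In both cases (\ref{key}) holds. If the root has only one child $c$, then $p(\Pi)=p(\Pi_c)$ and $W_t(\Pi,S)\geq W_t(\Pi_c,S)$, so the induction hypothesis applies. From now on the root has at least two children, and $i$ denotes its speaker.

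\vspace{0.2cm}
\emph{Step 1. Interpolation.} Split the children of the root into two nonempty groups. For $k=0,1$, let $\Pi_k$ be the protocol in which the root keeps only the children of group $k$, with renormalized probabilities. Both protocols have fewer nodes than $\Pi$. Put $p_k=p(\Pi_k)$, and number the groups so that $p_0\leq p_1$.

For $0<\theta<1$, let $\Pi^\theta$ be the protocol $\Pi$ with the probabilities at the root rescaled so that the groups have masses $1-\theta$ and $\theta$. Then $\Pi$ is one of the $\Pi^\theta$, and
\[
p(\Pi^\theta)=(1-\theta)p_0+\theta p_1.
\]
By (\ref{rec}), the value $V_\theta(S)=W_t(\Pi^\theta,S)$ is an affine function of $\theta$, which we extend to $[0,1]$. The same recursion shows that
\begin{eqnarray}
&&V_\theta(S)\ \mbox{does not depend on }\theta,\qquad \mbox{if } i\in S;\label{P1}\\
&&V_\theta(S)\geq V_\theta(S\cup\{i\}),\qquad\qquad\quad\ \ \mbox{if } i\notin S,\ |S|<t;\label{P2}\\
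&&V_k(S)\geq W_t(\Pi_k,S),\qquad\qquad\qquad\mbox{for } k=0,1.\label{P3}
\end{eqnarray}
Set
\[
F(\theta,z)=\sum_Sw_S(z)\big(V_\theta(S)-g_S(z)\big).
\]
This function is affine in $\theta$. By (\ref{P3}) and the second induction hypothesis,
\begin{equation}\label{ends}
F(k,z)\geq0\qquad\mbox{whenever } h(z)\leq p_k,\quad k=0,1.
\end{equation}
We must show that $F(\theta,z)\geq0$ when $h(z)\leq p(\Pi^\theta)$. If $h(z)\leq p_0$, this follows from (\ref{ends}). So we may assume that $p_0<p_1$. On the set $\mathcal Z_0=\{z\in\mathcal Z:\ p_0\leq h(z)\leq p_1\}$, define
\[
\theta(z)=\frac{h(z)-p_0}{p_1-p_0},\qquad \Gamma(z)=F(\theta(z),z).
\]
It is enough to prove that $\Gamma\geq0$ on $\mathcal Z_0$. Indeed, $F(\cdot,z)$ is then nonnegative at $\theta(z)$ and at $1$, and hence on $[\theta(z),1]$. This interval contains every $\theta$ with $p(\Pi^\theta)\geq h(z)$.

\vspace{0.2cm}
\emph{Step 2. A negative minimum.} Suppose that $\Gamma$ takes a negative value. On $\mathcal Z_0$ we have $F(1,z)\geq0$ and $F(0,z)\geq-\sum_Sw_S$. Therefore
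\[
\Gamma(z)\geq-(1-\theta(z))\sum_Sw_S\geq-\frac{\mathbb{P}(Y<n)}{p_1-p_0}\sum_Sw_S .
\]
The right side tends to $0$ as $\beta\to\infty$, uniformly in $a_1,...,a_n$. So $\Gamma$ attains a negative minimum on the closed set $\mathcal Z_0$.

Let $z$ be any point where this minimum is attained. By (\ref{ends}),
\begin{equation}\label{inside}
p_0<h(z)<p_1 .
\end{equation}
In particular, $h(z)>0$, and $z$ is a local minimum of $\Gamma$ in $\mathcal Z$. At the point $z$, put
\[
\Delta_S=V_{\theta(z)}(S)-g_S,\qquad
\kappa=\sum_Sw_S\frac{V_1(S)-V_0(S)}{p_1-p_0}-\binom{n-1}{t}.
\]
Differentiating $\Gamma$ and using (\ref{id2}), we obtain
\begin{equation}\label{grad}
\partial_j\Gamma=\Gamma_j+\kappa\,\partial_jh,\qquad \partial_\beta\Gamma=\Gamma_\beta+\kappa\,\partial_\beta h,
\end{equation}
where $\Gamma_j=\sum_S\Delta_S\,\partial_jw_S$ and $\Gamma_\beta=\sum_S\Delta_S\,\partial_\beta w_S$. If $w'_S$ denotes the weight $w_S$ with $t$ replaced by $t-1$, then
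\begin{equation}\label{parts}
\Gamma_j=\sum_{|S|\leq t-1,\ j\notin S}w'_S\,\Delta_{S\cup\{j\}},\qquad
\Gamma_\beta=\sum_{|S|\leq t-1}w'_S\,\Delta_S .
\end{equation}

\vspace{0.2cm}
\emph{Step 3. At a minimum point, no $a_j$ equals $1$.} Suppose that the set $J=\{j:\ a_j=1\}$ is not empty, and let $j\in J$. Then $N=N_j+1$, so that
\[
\mathbb{P}(N_j\geq n-1)=h(z)=p(\Pi^{\theta(z)}).
\]
Apply Lemma \ref{lem2} to $\Pi^{\theta(z)}$. To the resulting protocol apply the first induction hypothesis, with $n-1$ parties, budget $t-1$, and the point $z$ without its $j$-th coordinate. Since $(n-1)-(t-1)=n-t$, the probabilities subtracted in that instance of (\ref{key}) are the $g_{S\cup\{j\}}$. By (\ref{parts}) we conclude that
\begin{equation}\label{sat}
\Gamma_j\geq0,\qquad j\in J.
\end{equation}
Now multiply $\beta$ and all the $a_j$ with $j\notin J$ by a factor $s$. For $s$ near $1$ the point stays in $\mathcal Z_0$, so the derivative of $\Gamma$ at $s=1$ vanishes. Each $w_S$ is homogeneous of degree $t$ in $z$. Hence (\ref{grad}) and Euler's identity give
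\[
0=t\,\Gamma(z)-\sum_{j\in J}\Gamma_j+\kappa\Big(\beta\,\partial_\beta h+\sum_{j\notin J}a_j\,\partial_jh\Big).
\]
Here $t\,\Gamma(z)<0$, the $\Gamma_j$ are nonnegative by (\ref{sat}), and the last bracket is nonnegative. Thus $\kappa>0$. For $j\in J$, it follows from (\ref{grad}), (\ref{sat}) and Lemma \ref{lem1} that $\partial_j\Gamma>0$. A small decrease of $a_j$ then lowers $\Gamma$, which is impossible.

\vspace{0.2cm}
\emph{Step 4. Moving the parameter of the speaker.} By (\ref{id1}),
\[
\Gamma(z)=\sum_{S\not\ni i}w_S\,V_{\theta(z)}(S)+\sum_{S\ni i}w_S\,V_{\theta(z)}(S)-\mathbb{E}\left[\binom Nt\mathbf 1_{\{N\geq n\}}\right].
\]
Each of the three terms is affine in $a_i$. In the first, $w_S$ does not depend on $a_i$, and $\theta(z)$ is affine in $a_i$. In the second, $w_S$ is linear in $a_i$, and its coefficient is constant by (\ref{P1}). The third is an expectation over $B_i$.

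We claim that $\partial_i\Gamma\leq0$ at the minimum point $z$. By Step 3, $a_i<1$. If $a_i>0$, then $\partial_i\Gamma=0$. Suppose that $a_i=0$. Then $\beta>0$, because $h(z)>0$, and so $\partial_\beta\Gamma=0$. Since $B_i=0$, we have $\partial_ih=\partial_\beta h$ and $g_{S\cup\{i\}}=g_S$. Also $w'_S=0$ whenever $i\in S$. By (\ref{P2}), $\Delta_{S\cup\{i\}}\leq\Delta_S$ for $i\notin S$ and $|S|<t$. Therefore (\ref{parts}) gives $\Gamma_i\leq\Gamma_\beta$, and (\ref{grad}) gives $\partial_i\Gamma\leq\partial_\beta\Gamma=0$. This proves the claim.

Finally, increase $a_i$, keeping the other coordinates fixed, until $a_i=1$ or $h=p_1$. The point stays in $\mathcal Z_0$, and $\Gamma$ does not increase, being affine in $a_i$ with nonpositive slope. We thus arrive at another minimum point, which contradicts either Step 3 or (\ref{inside}). Hence $\Gamma\geq0$ on $\mathcal Z_0$, and Lemma \ref{lem3} is proved. \hfill\qed

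\begin{remark}
Taking $\beta=0$ and $a_1=...=a_n=p(\Pi)^{1/n}$ in (\ref{key}), we find that the average of $W_t(\Pi,S)$ over the sets with $|S|=t$ is at least $p(\Pi)^{1-t/n}$. So Lemma \ref{lem3} contains (\ref{ggl}).
\end{remark}

\textbf{Proof of Theorem \ref{th1}.} If $t=n$, the adversary can steer the execution to a leaf with output $1$, and both sides of (\ref{iso}) equal $1$. If $t<n$, apply Lemma \ref{lem3} with $z=(0,...,0,\lambda)$. Then $h(z)=p$, the only nonzero weight is $w_\emptyset=\lambda^t/t!$, and $g_\emptyset=I_n(t,p)$. This gives (\ref{iso}).

To prove optimality, let $m\geq n$, and define $q_m\in(0,1)$ by $\mathbb{P}(\mathrm{Bin}(m,q_m)\geq n)=p$. By the Poisson limit theorem and monotonicity, $mq_m\to\lambda$ as $m\to\infty$. Consider the following protocol, in which every message is a bit equal to $1$ with probability $q_m$. Party $1$ speaks until it sends a $1$, then party $2$ speaks until it sends a $1$, and so on. The output is $1$ if party $n$ sends its $1$ within the first $m$ messages. Otherwise the protocol stops after $m$ messages, with output $0$. The honest probability of the output $1$ is $p$.

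Draw independent bits $\xi_1,...,\xi_m$ with mean $q_m$, and let $\xi_k$ be the $k$-th message proposed, whenever the speaker is not yet corrupted. If the output is $1$, then every party has sent a $1$. For each party which was never corrupted, this message is a different one of the $\xi_k$. Hence the number $K$ of corruptions satisfies
\begin{equation}\label{count}
K\geq n-(\xi_1+...+\xi_m)\qquad\mbox{whenever the output is }1.
\end{equation}
It follows that $W_t\leq\mathbb{P}(\mathrm{Bin}(m,q_m)\geq n-t)$, which tends to $I_n(t,p)$ as $m\to\infty$. \hfill\qed

\vspace{0.3cm}
\textbf{Proof of Theorem \ref{th2}.} Let $Q(u)$ be the $Q$-mass of the leaves below $u$. For a child $c$ of a node $u$ with $Q(u)>0$, put
\[
\ell(c)=\frac{Q(c)}{Q(u)\,\pi(c|u)} .
\]
Let $L_j(u)$ be the product of the factors $\ell$ over the messages of party $j$ on the path to $u$. Let $m_j(u)$ be the minimum of $L_j$ along this path, including the initial value $1$. The conjugate density then factorizes as $Q(u)/P(u)=\prod_jL_j(u)$. Moreover, $\sum_c\pi(c|u)L_j(c)=L_j(u)$.

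The attack at a node $u$ with speaker $i$ is the following. If $i$ is not corrupted and proposes $c$, the adversary lets $c$ stand with probability $m_i(c)/m_i(u)$, and otherwise corrupts $i$. A corrupted speaker, old or new, sends $c$ with probability proportional to $\pi(c|u)(L_i(c)-m_i(c))$.

We claim that the execution reaches $u$ with corrupted set $S$ with probability
\begin{equation}\label{joint}
P(u)\prod_{j\in S}\big(L_j(u)-m_j(u)\big)\prod_{j\notin S}m_j(u).
\end{equation}
This holds at the root. In a step from $u$, only the factor of the speaker $i$ changes. The uncorrupted mass $m_i(u)$ sends $\pi(c|u)m_i(c)$ to the child $c$. The old and the new corrupted masses add up to
\[
L_i(u)-\sum_c\pi(c|u)m_i(c)=\sum_c\pi(c|u)\big(L_i(c)-m_i(c)\big),
\]
and the attack distributes this total according to the terms on the right. This proves (\ref{joint}). Summing over $S$, we see that the transcript has law $Q$, and that party $j$ is corrupted with probability $\tau_j=1-\mathbb{E}_Q(m_j/L_j)$. Here and below, $L_j$ and $m_j$ are evaluated at the final leaf.

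Consider the process $A_j=-\log m_j+m_j/L_j-1$, which starts at $0$. For a child $c$ of $u$ with $Q(c)>0$,
\[
A_j(c)\leq-\log m_j(u)+\frac{m_j(u)}{L_j(c)}-1.
\]
This is an equality if $L_j(c)\geq m_j(u)$, and otherwise it follows from $\log y\leq y-1$. Since $1/L_j$ is a supermartingale under $Q$, so is $A_j$. Hence $\mathbb{E}_Q(-\log m_j)\leq\tau_j$, and by Jensen's inequality
\[
\mathbb{E}_Q\log L_j=\mathbb{E}_Q\Big(-\log\frac{m_j}{L_j}\Big)-\mathbb{E}_Q(-\log m_j)\geq-\log(1-\tau_j)-\tau_j .
\]
The left sides add up to $D$. The function $-\tau-\log(1-\tau)$ is convex and at least $\tau^2/2$. A second use of Jensen's inequality, over $j$, gives both assertions.

For the optimality stated after the theorem, take the protocols from the proof of Theorem \ref{th1} with $\lambda=(1-\tau)n$. By (\ref{count}), an attack which surely produces the output $1$ has $\mathbb{E}K\geq n-mq_m$, and this tends to $\tau n$ as $m\to\infty$. On the other hand, Stirling's formula gives $n^{-1}\log(1/p)\to-\tau-\log(1-\tau)$. \hfill\qed

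\vspace{0.3cm}
\textbf{Proof of Theorem \ref{th3}.} Fix integers $r,m\geq1$. The parties speak in order. Each sends fair signs until the walk formed by its own signs has range $r$ (maximum minus minimum, the starting point $0$ included), or has made $m$ steps. The output is $1$ if the sum of the $n$ final positions is positive and $0$ if it is negative. A tie is decided by the first sign of party $1$. By symmetry, the honest output is fair, and it suffices to bound $W_t$.

Let $X$ be the final position of an honest walk. It is centered, and its variance $\sigma^2$ is the expected number of steps. A simple random walk at an end of an interval of $k$ visited sites needs on average $k$ steps to visit a new site. Hence
\begin{equation}\label{sigma}
\sigma^2\to1+2+...+r=\frac{r(r+1)}2\qquad\mbox{as } m\to\infty .
\end{equation}

Draw the honest signs of all the parties in advance. Their final positions $X_1,...,X_n$ are independent copies of $X$. Suppose that party $j$ is corrupted at position $y_j$, when it has proposed to move to $y_j'=y_j\pm1$. Its actual walk passes through $y_j$ and has range at most $r$. So it ends at a position not exceeding $y'_j+r+1$. Consequently, the actual sum of the final positions is at most
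\[
\sum_{j=1}^nX_j+(r+1)t+R,\qquad R=\sum_{j\ \mathrm{corrupted}}(y'_j-X_j).
\]
The adversary never sees the honest signs which come after a corruption. Given the execution, they are therefore independent and fair. By optional stopping, the terms of $R$ are conditionally independent and centered, and they are bounded by $r$. Thus $\mathbb{E}R^2\leq tr^2=o(n)$, uniformly over all attacks. The central limit theorem now gives
\[
\limsup_{n\to\infty}W_t\leq\Phi\big((r+1)x/\sigma\big).
\]
By (\ref{sigma}), $(r+1)/\sigma\to\sqrt2$ when first $m\to\infty$ and then $r\to\infty$. A diagonal choice of $r$ and $m$ yields (\ref{two}). \hfill\qed

\section{Proof of Corollaries}\label{sec4}

Both corollaries follow from Theorem \ref{th1} and standard estimates for the Poisson law. Throughout, $\lambda$ is defined by $\mathbb{P}(Y_\lambda\geq n)=p$.

\vspace{0.2cm}
\textbf{Proof of Corollary \ref{co1}.} For $k,\mu>0$,
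\[
k\log\frac k\mu-k+\mu=\int_\mu^k\frac{k-s}{s}\,ds\geq\frac{(k-\mu)^2}{2\max\{k,\mu\}} .
\]
By the exponential Markov inequality, $\exp\{-(k-\mu)^2/(2\max\{k,\mu\})\}$ therefore bounds $\mathbb{P}(Y_\mu\geq k)$ when $k\geq\mu$, and $\mathbb{P}(Y_\mu\leq k)$ when $k\leq\mu$.

Put $\mu=n-\sqrt{2n\log(1/p)}$. The case $t=n$ is trivial, so let $t<n$. Then $0<n-t\leq\mu<n$. The first bound gives $\mathbb{P}(Y_\mu\geq n)\leq p$, whence $\lambda\geq\mu$. By Theorem \ref{th1} and the second bound,
\[
1-W_t(\Pi)\leq\mathbb{P}(Y_\lambda<n-t)\leq\mathbb{P}(Y_\mu\leq n-t)\leq\exp\left\{-\frac{(\mu-n+t)^2}{2n}\right\},
\]
which is (\ref{conc}). \hfill\qed

\vspace{0.3cm}
\textbf{Proof of Corollary \ref{co2}.} Let $T_k$ be a sum of $k$ independent standard exponential variables, so that $\mathbb{P}(Y_\lambda\geq k)=\mathbb{P}(T_k\leq\lambda)$. For fixed $p$, the central limit theorem gives
\[
\lambda=n+\sqrt n\,\Phi^{-1}(p)+o(\sqrt n).
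\]
Applying the same theorem to $I_n(t,p)=\mathbb{P}(T_{n-t}\leq\lambda)$, we obtain (\ref{gauss}).

If $t/n\to\tau\in(0,1)$, then $k=n-t-1$ is less than $\lambda$ for large $n$. So $1-I_n(t,p)=\mathbb{P}(Y_\lambda\leq k)$ lies between $\mathbb{P}(Y_\lambda=k)$ and $n\,\mathbb{P}(Y_\lambda=k)$. Since $\lambda/n\to1$, Stirling's formula gives (\ref{ld}).

Finally, if $n$ and $t$ are fixed and $p\to0$, then $\lambda\to0$. Hence $p\sim\lambda^n/n!$ and $I_n(t,p)\sim\lambda^{n-t}/(n-t)!$, which proves (\ref{small}). \hfill\qed

\end{document}
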